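\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}

\newcommand{\F}{{\mathcal F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Invariant Measures and Nodal Separators]{Invariant Measures and Nodal Separators. Non-dicritical Foliations of the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32S65, 37F75, 32U40}

\begin{document}

\begin{abstract}
We determine the non-dicritical holomorphic foliations of ${\mathbb P}^2_{\mathbb C}$ that have a transverse invariant measure without atoms: they are the logarithmic foliations with real residues. In particular, a non-dicritical foliation without invariant algebraic curves has no transverse invariant measure, as Brunella proved when all the singularities are hyperbolic. After reduction of singularities, the measure is forced to charge the separators of a nodal point. We prove that, on any projective surface, such a measure makes the foliation transversely projective. This gives the structure of all reduced foliations with a diffuse invariant current of positive self-intersection.
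\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following problem is a basic one in the ergodic theory of holomorphic foliations (see \cite{Bru2, Reb} and \cite[\S 4]{Tou}):
\begin{quote}\em
Which foliations of $\PP^2_\C$ have a transverse invariant measure that is not carried by algebraic curves? Does a foliation with a transverse invariant measure always have an invariant algebraic curve?
\end{quote}

A transverse invariant measure is the same thing as a closed positive $(1,1)$-current directed by the foliation. We call it an {\em invariant current}, and we say that it is {\em diffuse} if the measure has no atoms. By \cite{CLS}, the support of a nonzero invariant current on $\PP^2_\C$ contains a singular point. Brunella \cite{Bru2} showed that there is no nonzero diffuse invariant current when all the singularities are hyperbolic, and Rebelo \cite{Reb} has obtained invariant curves by dynamical methods under other assumptions. For foliations without singularities on compact K\"ahler manifolds, Touzet \cite{Tou} proved that an invariant measure yields a compact leaf or an invariant transverse metric of constant curvature. When real quotients of eigenvalues are allowed, diffuse invariant currents do exist on $\PP^2_\C$; see \cite{AR, DNS}.

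Our first result solves the problem for all {\em non-dicritical} foliations, those whose reduction of singularities creates only invariant exceptional curves. The singularities may be degenerate or non-linearizable.

\begin{theorem}\label{teo:I}
Let $\F$ be a non-dicritical foliation of $\PP^2_\C$. Then $\F$ has a nonzero diffuse invariant current if and only if it is defined by a logarithmic form with real residues
$$
\sum_{i=1}^k\lambda_i\frac{dP_i}{P_i};\qquad \lambda_i\in\R^*,\quad \sum_{i=1}^k\lambda_i\deg P_i=0.
$$
In particular, if $\F$ has no invariant algebraic curve, it has no nonzero transverse invariant measure.
\end{theorem}

The starting point is an idea of Cano, Ravara-Vago and Soares \cite{CRS}, who used it for germs of foliations in $(\C^3,0)$. After reduction of singularities, the leaves pass freely through the saddles. Only the nodal points can retain them, on the separators $|y|=c|x|^\lambda$ of Mar\'{\i}n and Mattei \cite{MM}. Hence any obstruction has to be nodal or dicritical. We apply this principle to a measure instead of a leaf. A diffuse invariant current has no density at a saddle, so that an intersection count obliges it to reach a dicritical curve or a nodal point.

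It remains to understand the nodal case. We do so on any projective surface.

\begin{theorem}\label{teo:II}
Let $\F$ be a foliation with simple singularities on a smooth projective surface $X$, having a diffuse invariant current $T$ with $T\cdot T>0$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is a generically finite morphism $Y\to X$ of degree one or two such that the pull-back of $\F$ is defined by $\partial\psi$, where $\psi$ is a real pluriharmonic function with logarithmic poles on $Y$.
\item[(ii)] The foliation $\F$ is the pull-back, by a dominant rational map, of a Riccati foliation whose monodromy is conjugate to a subgroup of $\mathrm{PSU}(2)$.
\end{itemize}
\end{theorem}

Recall that $\F$ is {\em transversely projective} if there are rational $1$-forms $\omega_0,\omega_1,\omega_2$, the first one defining $\F$, such that
\begin{equation}\label{eq:MC}
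d\omega_0=\omega_0\wedge\omega_1,\quad d\omega_1=\omega_0\wedge\omega_2,\quad d\omega_2=\omega_1\wedge\omega_2.
\end{equation}
Such foliations are described by Loray, Pereira and Touzet \cite{LPT}. With their description, we deduce Theorems \ref{teo:I} and \ref{teo:II} from the next statement, which is the core of the paper.

\begin{theorem}\label{teo:III}
Let $\F$ be a foliation with simple singularities on a smooth projective surface and let $T$ be a diffuse invariant current. Then $T\cdot T>0$ if and only if the support of $T$ contains a nodal point. In this case $\F$ is transversely projective.
\end{theorem}

The proof goes as follows. Around a nodal point the measure is invariant by rotations. This symmetry singles out a transverse projective structure along almost every leaf coming from that point. The structure is only measurable, and we know nothing about the closure of those leaves, so the usual extension theorems do not apply. We use the structure instead to lift the current to a projective threefold. The lifted current is closed and has positive density on a germ of surface over the nodal point. A count of auxiliary polynomials then shows that this germ is algebraic.

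For foliations with arbitrary singularities we obtain:

\begin{corollary}\label{cor}
Let $\F$ be any foliation of $\PP^2_\C$ without invariant algebraic curves. A nonzero invariant current must have positive Lelong number at some dicritical point, and after reduction of singularities its support contains no nodal point.
\end{corollary}

We do not decide whether such a current can exist. More generally, we do not classify the diffuse invariant currents with $T\cdot T=0$.

\section{Invariant Currents and Simple Points}\label{sec:prelim}

We collect here the notation and the standard facts to be used; see \cite{Bru3} for foliations and \cite{Dem} for currents. The surface $X$ is smooth and projective, $\F$ has isolated singularities, and $v$ denotes a local holomorphic vector field generating $\F$. We put $dd^c=\frac{i}{\pi}\partial\bar\partial$.

A singular point is {\em simple} if, up to a factor, the eigenvalues of $v$ are $1,\lambda$ with $\lambda\notin{\mathbb Q}_{>0}$. It is a {\em complex saddle} if $\lambda\notin\R$, a {\em real saddle} if $\lambda<0$, a {\em saddle-node} if $\lambda=0$ and a {\em nodal point} if $\lambda>0$. Complex saddles and nodal points are linearizable. If $\lambda\neq0$, then $|v|$ is comparable to the distance to the point. By Seidenberg's theorem, finitely many blow-ups make all the singularities simple. If $\F$ is non-dicritical, every sequence of point blow-ups has only invariant exceptional curves.

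An {\em invariant current} is a closed positive $(1,1)$-current $T$ with $i_vT=0$. In a flow box with first integral $c$ it is of the form $\int[c=a]\,d\mu(a)$, and the measures $\mu$ are invariant by holonomy. The leaf of an atom has finite area, so it is closed in $X\setminus\Sing\F$ and its closure is an algebraic curve. Thus $T$ is the sum of a diffuse invariant current and a countable combination of invariant algebraic curves. A diffuse current gives no mass to any germ of curve.

We use several times the theorem of Skoda and El Mir: a closed positive current of finite mass on the complement of an analytic set remains closed when extended by zero. For instance, the restriction of $T$ to a saturated Borel set is an invariant current. Nonzero diffuse invariant currents can also be pushed forward and pulled back by dominant rational maps between surfaces, discarding the parts carried by curves.

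Let $m$ be the trace measure of $T$ and let $B_r$ be the ball of radius $r$ in coordinates $z$ centered at $p$. The quotient $m(B_r)/\pi r^2$ decreases to the Lelong number $\nu(T,p)$ as $r\to0$. Fix a smooth convex nondecreasing function $M$, constant for $t\leq-1$ and equal to $t$ for $t\geq0$. Then $0\leq M'\leq1$ and $\max(t,-1)\leq M(t)\leq\max(t,0)$. The function
$$
\ell_r=M(\log|z|-\log r)+\log r
$$
is smooth and plurisubharmonic, and it equals $\log|z|$ for $|z|\geq r$. It satisfies
\begin{equation}\label{eq:lelong}
|d\ell_r|\leq \frac1{|z|},\qquad \int_{|z|\leq r}T\wedge dd^c\ell_r\geq\nu(T,p).
\end{equation}

Let $\chi_r$ be a cut-off function that vanishes on the balls $B_{r/2}$ around the singular points, equals $1$ outside the balls $B_r$, and satisfies $|d\chi_r|\leq C/r$. Let $\alpha$ be a Borel family of $1$-forms on almost all leaves, locally bounded on $X\setminus\Sing\F$ together with its first derivatives along the leaves. Stokes' formula on the plaques and a partition of unity give $\int d(\chi_r\alpha)\wedge T=0$. Hence
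\begin{equation}\label{eq:stokes}
\Big|\int\chi_r\,d\alpha\wedge T\Big|\leq\frac Cr\sum_{p\in\Sing\F}\int_{B_r\setminus B_{r/2}}|\alpha|\,dm.
\end{equation}

\section{Currents Around a Saddle Point}

In this section we show that a diffuse invariant current $T$ has zero Lelong number at the simple points that are not nodal. The statements are local. Related results are in \cite{Bru1, Bru2, McQ}, and in \cite{Che} for linear singularities.

\begin{lemma}\label{lem:support}
The support of $T$ contains neither complex saddles nor saddle-nodes.
\end{lemma}

\begin{proof}
Let $h$ be the holonomy of a separatrix, acting on a transversal disc. If the forward or the backward iterates of a compact set $K$ converge uniformly to $0$, then $\mu(K)=0$, because $\mu$ is invariant and $\mu(\{0\})=0$.

At a complex saddle we have $|h'(0)|\neq1$, so $\mu$ vanishes on a small transversal disc. The saturation of this disc, together with the separatrices, is a neighborhood of the point \cite[Proposition 1]{CRS}. Hence $T$ vanishes there.

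At a saddle-node we write $v=x^{k+1}\partial_x+B(x,y)\partial_y$ with $B(0,y)=y$. Take a bidisc $|x|\leq\epsilon$, $|y|\leq\delta$ on which $|\partial_yB-1|\leq1/2$. The holonomy of $x=0$ is tangent to the identity and is not the identity. Its petals cover a punctured disc, on which $\mu$ therefore vanishes. After reducing $\epsilon$, the support of $T$ does not meet $\{|x|\leq\epsilon,\,|y|=\delta\}$. Thus every path in $0<|x|<\epsilon$ can be lifted to the leaves of the support without leaving the bidisc.

Fix $x_0$ with $|x_0|<\epsilon$ and $x_0^k\in\R_{<0}$. Along the real flow of $v$, the coordinate $x$ goes radially from $x_0$ to $0$ as the time tends to $+\infty$. The orbits of two points $(x_0,y)$, $(x_0,y')$ of the support stay in the bidisc and satisfy $\frac d{dt}|y-y'|\geq\frac12|y-y'|$. So $y=y'$. Since $\mu$ has no atoms, the support does not meet the disc $x=x_0$ at all. By lifting paths, it meets no disc $x=x_1$ with $0<|x_1|<\epsilon$. Hence $T=0$ near the origin.
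\end{proof}

\begin{lemma}\label{lem:saddle}
If $p$ is a real saddle, then $\nu(T,p)=0$.
\end{lemma}

\begin{proof}
Take the separatrices as axes, so that $v=x\partial_x-\lambda(1+f)y\partial_y$ with $\lambda>0$ and $f(0)=0$. The function $u=\lambda\log|x|+\log|y|$ satisfies $v(u)=-\lambda f/2$. Hence its derivative along the leaves is bounded.

Let $G\geq0$ be smooth, with $G(t)=1$ for $t\leq0$ and $G(t)=0$ for $t\geq1$. For $A>0$ put $g=G(u+A)$. This function is smooth, equals $1$ near the axes, and its derivative along the leaves is bounded independently of $A$. Let $\chi$ be a cut-off function supported in a small ball $B$ and equal to $1$ near $p$. Since $T$ is closed,
$$
\int g\,T\wedge dd^c(\chi\ell_r)=-\int T\wedge dg\wedge d^c(\chi\ell_r).
$$
Put $W_A=B\cap\{u\leq1-A\}$. By (\ref{eq:lelong}), for small $r$ the left side is at least $\nu(T,p)-C\,m(W_A)$, and the right side is at most $C\int_{W_A}|z|^{-1}dm$. The constants do not depend on $A$. The function $|z|^{-1}$ is integrable, since $m(B_r)\leq Cr^2$. As $A\to\infty$, the sets $W_A$ decrease to the axes, which have no mass. Thus $\nu(T,p)=0$.
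\end{proof}

\section{Currents Without Nodal Points}

We now pass from the local statements to intersection numbers. The computation is of the kind introduced by McQuillan \cite{McQ} and Brunella \cite{Bru1}.

\begin{proposition}\label{prop:index}
Assume that $\F$ has simple singularities. Let $T$ be a diffuse invariant current whose support contains no nodal point. Then $T\cdot S=0$ for every invariant current $S$, diffuse or not.
\end{proposition}

\begin{proof}
Write $T=\theta+dd^c\varphi$, where $\theta$ is a smooth closed form. The equation $i_vT=0$ reads $i_v\theta=-\frac i\pi\bar\partial(v\varphi)$. Hence the distribution $v\varphi$ is a smooth function, also at the singular points. Define a $1$-form $\alpha$ of type $(1,0)$ on the leaves by $\alpha(v)=v\varphi$. It does not depend on the choice of $v$, and $\theta=\frac i\pi d\alpha$ on the leaves.

We claim that $|\alpha|=|v\varphi|/|v|$ is bounded. This is clear near a singular point outside $\supp T$, where $\varphi$ is smooth. By Lemma \ref{lem:support}, any other singular point $p$ is a real saddle, and it suffices to see that $(v\varphi)(p)=0$. The Riesz representation gives
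$$
|\nabla\varphi(z)|\leq C+C\int_{B_1}|z-\zeta|^{-3}dm(\zeta)
$$
near $p$. So the mean value of $|v\varphi|$ on $B_r$ is at most
$$
\frac C{r^3}\int_{B_r}|\nabla\varphi|\leq Cr+C\int_{B_1}\min\Big(\frac1{r^2},\frac r{|\zeta|^3}\Big)dm(\zeta)
\leq Cr+C\sum_{j\geq0,\ 2^jr\leq1}2^{-j}\,\frac{m(B_{2^jr})}{(2^jr)^2}.
$$
This tends to zero by Lemma \ref{lem:saddle}, and the claim follows.

Now apply (\ref{eq:stokes}) to the current $S$. Its mass in $B_r$ is $O(r^2)$, hence $\int\chi_r\theta\wedge S=O(r)$. In the limit, $T\cdot S=\int\theta\wedge S=0$.
\end{proof}

\section{Measures Around a Nodal Point}\label{sec:node}

Let $p$ be a nodal point, with $v=x\partial_x+\lambda y\partial_y$ on the unit bidisc. Our aim in this section is to extract a transverse projective structure from an invariant measure.

Let $V$ be the bidisc with the axes removed. On its universal cover, the first integral
$$
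w=\log y-\lambda\log x
$$
is a submersion onto $\C$ with connected fibers. Hence a transverse object on $V$ that is invariant by holonomy corresponds to an object on the $w$-plane invariant by the translations in $2\pi i({\mathbb Z}+\lambda{\mathbb Z})$. This group is dense in $i\R$.

\begin{remark}\label{rk:constant}
A meromorphic function of $w$ with this invariance is constant. In particular, a foliation with a nodal point has no nonconstant rational first integral. By taking symmetric functions, the same holds for its pull-back to any generically finite cover.
\end{remark}

In the same way, the transverse measure of a diffuse invariant current $T$ is
$$
\mu=\frac1{2\pi}\,d\sigma(\re w)\otimes d\im w
$$
for a positive measure $\sigma$ on $\R$. Equivalently, on the bidisc we have
\begin{equation}\label{eq:separators}
T=\int T_a\,d\sigma(a);\qquad T_a=dd^c\max(\log|y|,\,a+\lambda\log|x|).
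\end{equation}
The current $T_a$ is carried by the separator $|y|=e^a|x|^\lambda$, and $\nu(T_a,p)=\min(1,\lambda)$. Thus $\nu(T,p)>0$ as soon as $p\in\supp T$.

\begin{definition}
Let $\mu$ be a positive measure on a Riemann surface and let $q\in\supp\mu$. The point $q$ is {\em thick} if $\mu$ is, near $q$, the area form of a smooth conformal metric of constant curvature. It is {\em thin} if the germs at $q$ of holomorphic vector fields whose real flow preserves $\mu$ form a real line, spanned by a field that does not vanish at $q$.
\end{definition}

The two cases exclude each other. In both there is a {\em distinguished coordinate} $H$ at $q$, determined by the germ of $\mu$ up to a M\"obius transformation. At a thick point, $H$ is a developing map of the metric. At a thin point, $H$ is a coordinate such that $i\partial_H$ spans the line of vector fields.

\begin{lemma}\label{lem:thin}
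For the above measure on the $w$-plane, almost every point is thin or thick. On the set of these points, the Schwarzian derivative $\{H;w\}$ is a Borel function of $\re w$ that takes countably many values.
\end{lemma}

\begin{proof}
The field $i\partial_w$ preserves $\mu$, so being thin or thick depends only on $a=\re w$. Let $w_0\in\supp\mu$ be neither thin nor thick, and put $a_0=\re w_0$. There is a germ $\xi=if(w)\partial_w$ at $w_0$ that preserves $\mu$, where $f$ is not a real constant.

Any nearby point of $\supp\mu$ at which $\im f\neq0$ is thick. Indeed, for fixed $\im w$, the equation $\operatorname{div}(\mu\,\xi)=0$ is a nonsingular first order linear differential equation for the distribution $\sigma$. Hence $\mu$ has a smooth positive density there, and it is the area form of a conformal metric. The flows of $\xi$ and $i\partial_w$ are conformal and preserve the area, so they are isometries. They act transitively near the point, so the curvature is constant.

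It follows that $f$ is real on the vertical line through $w_0$, and thus it is not constant. Move $w_0$ along this line so that $f'(w_0)\neq0$. Then $\im f\neq0$ at the nearby points off the line. Hence all the points of $\supp\sigma$ near $a_0$, other than $a_0$, are thick. Moreover $\sigma(\{a_0\})=0$. Otherwise the flow of $\xi$, which is tangent to the line, would preserve its length element, and $f$ would be constant.

So the values $a\in\supp\sigma$ that are neither thin nor thick form a countable set of measure zero. At thin points we have $\{H;w\}=0$. The thick points form an open set, on which $\{H;w\}$ is holomorphic and invariant by vertical translations, hence locally constant.
\end{proof}

\section{The Bundle of Transverse Projective Structures}\label{sec:bundle}

Here we regard the distinguished coordinates as a section of an algebraic bundle and we lift the current along this section.

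For a regular point $z$, let ${\mathcal P}_z$ be the set of germs at $z$ of submersive first integrals, where $H$ and $H'$ are identified if $\{H';H\}$ vanishes at $z$. Given a local submersive first integral $c$, the value of $\{H;c\}$ identifies ${\mathcal P}_z$ with $\C$. The chain rule
\begin{equation}\label{eq:chain}
\{H;c'\}=\{H;c\}\,(dc/dc')^2+\{c;c'\}
\end{equation}
makes $\mathcal P$ a bundle of affine lines on $X\setminus\Sing\F$, with transition functions constant along the leaves. A section is {\em flat} if it is locally constant along the leaves in these trivializations.

The bundle $\mathcal P$ is algebraic. To see this, cover $X\setminus\Sing\F$ by Zariski open sets with \'etale coordinates $z_1,z_2$ in which $\F$ is generated by $D=\partial_1+R\,\partial_2$, with $R$ regular. Trivialize $\mathcal P$ by $f=\{H;z_2\}$, computed along $z_1=\mbox{const}$. By (\ref{eq:chain}), the transition functions at $z$ depend only on the $3$-jet of the holonomy between the two transversals through $z$. This jet is obtained by implicit differentiation, so it is a regular function of $z$.

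\begin{remark}\label{rk:projective}
Differentiating $DH=0$, we find that flatness reads
$$
Df+2(\partial_2R)f+\partial_2^3R=0.
$$
This is equivalent to (\ref{eq:MC}) for the forms
$$
\omega_0=dz_2-R\,dz_1,\quad\omega_1=-\partial_2R\,dz_1,\quad\omega_2=-\partial_2^2R\,dz_1+f\omega_0.
$$
Hence $\F$ is transversely projective if $\mathcal P$ has a rational flat section.
\end{remark}

The vectors $(1,f)$ transform linearly. Thus $\mathcal P$ embeds in an algebraic vector bundle $E$ of rank two, away from the zero section. We extend $E$ to $X$ as a reflexive coherent sheaf, which is locally free since $X$ is a smooth surface. In a local frame of $E$, flatness is a linear equation
\begin{equation}\label{eq:flat}
v(e)=A(z)\,e.
\end{equation}
By Hartogs' theorem, the matrix $A$ is holomorphic at the singular points too. Let $Z=\PP(E)$ be the projective threefold of lines in $E$. It contains $\mathcal P$ as a Zariski open set.

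\begin{proposition}\label{prop:lift}
Assume that $\F$ has simple singularities. Let $T$ be a diffuse invariant current and let $e$ be a flat Borel section of $\mathcal P$, defined on almost every leaf. Then
$$
\langle\widehat T,\Theta\rangle=\int e^*\Theta\wedge T
$$
defines a closed positive current $\widehat T$ of bidimension $(1,1)$ on $Z$. Here the pull-back is taken along the leaves.
\end{proposition}

\begin{proof}
Over a flow box, $Z$ is the product of the box and $\PP^1_\C$, and $e$ is constant on each plaque. So $\widehat T$ is well defined, positive and closed over $X\setminus\Sing\F$. By the theorem of Skoda and El Mir, we only have to bound its mass.

Fix a K\"ahler form $\kappa$ on $X$ and a Hermitian metric on $E$. For $C_0$ large, the sum $\Omega$ of $C_0\kappa$ and the curvature form of ${\mathcal O}_Z(1)$ is a K\"ahler form on $Z$. Along the leaves we have
$$
e^*\Omega=C_0\kappa+dd^c\log|e|.
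$$
By (\ref{eq:flat}), the form $\alpha=d^c\log|e|$ satisfies $|\alpha|\leq C/|v|$, and its derivatives along the leaves are locally bounded outside $\Sing\F$. Both bounds are independent of the size of $e$. By Lemma \ref{lem:support} there is no saddle-node in $\supp T$, so $|\alpha|\leq C/r$ on $\supp T\cap(B_r\setminus B_{r/2})$ for small $r$. Now (\ref{eq:stokes}) gives
$$
\int\chi_r\,e^*\Omega\wedge T\leq C_0\int\kappa\wedge T+C\sum_{p\in\Sing\F}\frac{m(B_r)}{r^2},
$$
which stays bounded as $r\to0$.
\end{proof}

\section{Algebraicity at a Nodal Point}

This section contains the proof of Theorem \ref{teo:III}. We need a criterion of algebraicity. It rests on Siegel's method of auxiliary polynomials, as do the criteria of Bost \cite{Bos} and of Bogomolov and McQuillan \cite{BM}. In our case the order of vanishing is bounded by intersecting with a current.

\begin{proposition}\label{prop:algebraic}
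Let $Z\subset\PP^n_\C$ be a smooth projective threefold and let $\widehat T$ be a closed positive current of bidimension $(1,1)$ on $Z$. Let $T'$ be a closed positive $(1,1)$-current on a ball $B$ centered at $0\in\C^2$, with no mass on curves and with $\nu(T',0)>0$. Let $\gamma:B\dashrightarrow Z$ be a meromorphic map, holomorphic outside $0$, such that
\begin{equation}\label{eq:dominate}
\int_{B\setminus\{0\}}\gamma^*\Theta\wedge T'\leq\langle\widehat T,\Theta\rangle
\end{equation}
for every smooth $(1,1)$-form $\Theta\geq0$ on $Z$. Then the image of $\gamma$ is not Zariski dense.
\end{proposition}

\begin{proof}
Suppose that it is Zariski dense. Shrinking $B$, we may assume that its radius is less than one and that $\gamma$ is given by a holomorphic map $\tilde\gamma:B\to\C^{n+1}$ with $|\tilde\gamma(z)|\geq c|z|^a$ for some $a\geq0$. Let $\Omega$ be the Fubini--Study form and put $\delta=\langle\widehat T,\Omega\rangle$.

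The homogeneous polynomials of degree $k$, modulo those vanishing on $Z$, form a space of dimension at least $ck^3$. Vanishing to order $N$ at $0\in\C^2$ imposes $N(N+1)/2$ linear conditions. Hence for large $k$ there is such a polynomial $P$ for which $P\circ\tilde\gamma$ is not identically zero and has order $N\geq c'k^{3/2}$ at the origin. Put $N'=N-ak>0$. We shall prove that
\begin{equation}\label{eq:order}
N'\,\nu(T',0)\leq k\delta,
\end{equation}
which is impossible for large $k$.

In homogeneous coordinates $\zeta$, put $u=\log(|P(\zeta)|/|\zeta|^k)$, and scale $P$ so that $u\leq0$. Near the origin we have $u\circ\gamma\leq N'\log|z|+C_1$. For small $r$, define
$$
b_r=N'|\log r|-C_1-1,\qquad u_r=M(u+b_r)-b_r.
$$
The function $u_r$ is smooth on $Z$ and satisfies $\max(u,-b_r-1)\leq u_r\leq0$. The form $\Theta_r=k\Omega+dd^cu_r$ is nonnegative, and $\langle\widehat T,\Theta_r\rangle=k\delta$ because $\widehat T$ is closed. On $0<|z|\leq r$, the function $U_r=u_r\circ\gamma$ is a constant not greater than $-b_r$. In particular it is smooth on $B$.

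Let $0\leq\chi\leq1$ be a cut-off function in $B$, equal to $1$ near the origin. We have $0\leq\chi\ell_r/\log r\leq1+o(1)$ as $r\to0$, and $dd^cU_r\leq\gamma^*\Theta_r$. Integration by parts and (\ref{eq:dominate}) give
$$
\int\frac{U_r}{\log r}\,dd^c(\chi\ell_r)\wedge T'=\int\frac{\chi\ell_r}{\log r}\,dd^cU_r\wedge T'\leq(1+o(1))\,k\delta.
$$
We split the first integral into three parts. By (\ref{eq:lelong}), the ball $|z|\leq r$ contributes at least $(N'-o(1))\,\nu(T',0)$. On the rest of the neighborhood where $\chi=1$ the integrand is nonnegative. On the remaining region, $dd^c(\chi\ell_r)$ is a fixed smooth form, while $U_r/\log r$ is uniformly bounded and tends to zero outside the curve $P\circ\tilde\gamma=0$. Since $T'$ has no mass on this curve, the last contribution tends to zero. This proves (\ref{eq:order}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:III}]
If $\supp T$ contains no nodal point, then $T\cdot T=0$ by Proposition \ref{prop:index}. Assume that it contains a nodal point $p$, so that $\nu(T,p)>0$. The strict transform of $T$ under the blow-up of $p$ has no mass on curves, hence its class is nef (see \cite[Corollary 2.3]{DNS}). Therefore $T\cdot T\geq\nu(T,p)^2>0$.

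Take the notation of Section \ref{sec:node}. Let $U$ be the saturation of $V$ by $\F$ and let $T_U$ be the restriction of $T$ to this open set. The set $U$ is covered by countably many flow boxes whose transversals are sent by holonomy into the $w$-plane. By Lemma \ref{lem:thin}, almost every point of these transversals is thin or thick, and the distinguished coordinates give a Borel section $e$ of $\mathcal P$. They depend only on the germ of $\mu$, which is invariant by holonomy. Hence $e$ is single valued and flat. Let $\widehat T$ be the lift of $T_U$ given by Proposition \ref{prop:lift}.

By Lemma \ref{lem:thin}, there are a number $s\in\C$ and a Borel set $I\subset\R$ with $\sigma(I)>0$ such that $\{H;w\}=s$ when $\re w\in I$. The current $T'=\int_IT_a\,d\sigma(a)$ is closed on the bidisc, with $T'\leq T_U$ and $\nu(T',p)>0$.

The equation $\{H;w\}=s$ defines a holomorphic flat section $\gamma$ of $\mathcal P$ on the whole of $V$. In the first integrals $c=e^w$ near $y=0$ and $c=e^{-w/\lambda}$ near $x=0$, it is given respectively by
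$$
\{H;c\}=\frac{s+1/2}{c^2},\qquad\{H;c\}=\frac{\lambda^2s+1/2}{c^2}.
$$
Thus $\gamma$ is a meromorphic section of $E$ on the punctured bidisc, and also at $p$ by Levi's theorem. It agrees with $e$ almost everywhere for $T'$, so (\ref{eq:dominate}) holds.

By Proposition \ref{prop:algebraic}, the Zariski closure of the image of $\gamma$ is an irreducible surface $\Sigma\subset Z$. Over a Zariski open subset of $X$, it is a finite unramified cover contained in $\mathcal P$. Flatness is an algebraic condition, so it holds for all the branches of $\Sigma$. Their barycenter is a rational flat section of $\mathcal P$, and Remark \ref{rk:projective} applies.
\end{proof}

\section{Transversely Projective Foliations With a Nodal Point}

We now derive Theorem \ref{teo:II}. According to \cite[Theorem D]{LPT}, a transversely projective foliation $\F$ on $X$ has at least one of the following properties.
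\begin{enumerate}
\item[(a)] Its pull-back to a generically finite cover is defined by a closed rational $1$-form.
\item[(b)] It is the pull-back, by a rational map, of a Riccati foliation on a ruled surface.
\item[(c)] It has a transverse projective structure whose monodromy is the pull-back of a tautological representation, by a map from a Zariski open set $X_0\subset X$ to a polydisc Shimura modular orbifold ${\mathbb D}^n/\Gamma$.
\end{enumerate}
We need two facts about case (c). First, $\Gamma$ is arithmetic, so by Borel's lemma the monodromy along any holomorphic punctured disc in $X_0$ is quasi-unipotent. Second, a tautological representation is either unitary or conjugate to the action of $\Gamma$ on a factor of ${\mathbb D}^n$. Hence, unless the monodromy is unitary, it preserves a round disc of $\PP^1_\C$, and there is an equivariant holomorphic map from the universal cover of $X_0$ to this disc.

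\begin{lemma}\label{lem:shimura}
If $\F$ has a nodal point, then {\rm(c)} does not hold.
\end{lemma}

\begin{proof}
By Remark \ref{rk:constant}, the projective structure has constant Schwarzian derivative with respect to $w$. So it has on $V$ a chart $H=e^{\theta w}$ with $\theta\neq0$, or the chart $H=w$. Given integers $j,k\geq1$ and a general constant $c$, the map $t\mapsto(t^j,ct^k)$ sends a small punctured disc into $V\cap X_0$. Around it, $w$ increases by $2\pi i(k-\lambda j)$.

If $H=e^{\theta w}$, quasi-unipotence gives $\theta(k-\lambda j)\in{\mathbb Q}$ for all $j,k$. Then $\lambda$ is rational, which is false.

If $H=w$, the monodromy contains nontrivial vertical translations and is not unitary. The invariant disc must be a half plane, say $\re H<a$; the case $\re H>a$ is symmetric. On each of our punctured discs, the real part of the equivariant map is a harmonic function bounded from above, whose conjugate has period $2\pi(k-\lambda j)$. It is therefore $(k-\lambda j)\log|t|+O(1)$, and $k-\lambda j\geq0$. This fails for large $j$.
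\end{proof}

\begin{lemma}\label{lem:closed}
Assume that $\F$ has simple singularities, a nodal point and a nonzero diffuse invariant current. Then {\rm(a)} implies property {\rm(i)} of Theorem \ref{teo:II}, and the square of $\partial\psi$ descends to $X$.
\end{lemma}

\begin{proof}
Let $\eta$ be the closed form, defined on a cover $Y$. We may assume that the extension of function fields is Galois and that the foliation on $Y$ has simple singularities. By Remark \ref{rk:constant}, each element $g$ of the Galois group satisfies $g^*\eta=c_g\eta$ with $c_g$ a root of unity. So some power $\eta^{\otimes n}$ descends to $X$. By the same remark, it is a constant multiple of $dw^{\otimes n}$ at the nodal point. Hence $\eta$ has a simple pole along some curve, and we scale $\eta$ so that this residue is $1$.

The residue divisor $\sum\lambda_CC$ of $\eta$ is zero in $H^2(Y,\C)$. So there is a real function $\psi$ with $dd^c\psi=\sum\re\lambda_C\,[C]$. The form $\eta_0=2\partial\psi$ is closed and logarithmic. Its poles are invariant curves, hence $\eta_0(v)$ is holomorphic. At any nodal point of $Y$ we have $\eta=c\,dw$ with $c$ constant. There $\eta_0-(\re c)\,dw$ is holomorphic, so $\eta_0(v)$ vanishes at the point.

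Let $T$ be a nonzero diffuse invariant current on $Y$ and apply (\ref{eq:stokes}) to $\alpha=\arctan(\psi)\,d^c\psi$. Since $\psi$ is harmonic on almost every leaf, we get from Lemma \ref{lem:support}
$$
\int\chi_r\,\frac{d\psi\wedge d^c\psi}{1+\psi^2}\wedge T\leq C\sum_p\frac{m(B_r)}{r^2}\,\sup_{B_r}|\eta_0(v)|,
$$
where $p$ runs over the real saddles and the nodal points. At a real saddle the first factor tends to zero, by Lemma \ref{lem:saddle}. At a nodal point the second one does. Hence $\eta_0(v)=0$ almost everywhere for $m$. As $T$ has no mass on curves, $\eta_0(v)$ vanishes identically. The quotient $\eta_0/\eta$ is then a rational first integral, hence a constant, and our choice of residue gives $\eta=\eta_0=2\partial\psi$.

The periods of $\eta$ are purely imaginary and not all zero, so $c_g=\pm1$. Thus $\eta^{\otimes2}$ descends to $X$, and $\eta$ descends to a cover of degree at most two. We apply the above argument to that cover.
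\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:II}]
By Theorem \ref{teo:III}, the foliation has a nodal point and is transversely projective. In view of Lemmas \ref{lem:shimura} and \ref{lem:closed}, only case (b) remains. The rational map is dominant, since there is no rational first integral. The image of $T$ is a nonzero diffuse invariant current for the Riccati foliation. It induces on a general fiber a nonzero finite measure without atoms, invariant by the monodromy.

A divergent sequence in $\mathrm{PSL}_2(\C)$ has a subsequence that converges to a constant map outside one point, so it cannot preserve such a measure (this is Furstenberg's argument). The monodromy is therefore relatively compact, hence conjugate to a subgroup of $\mathrm{PSU}(2)$.
\end{proof}

\section{Conclusion}

It remains to prove Theorem \ref{teo:I} and Corollary \ref{cor}. Suppose first that $\F$ is defined by $\sum\lambda_i\,dP_i/P_i$, with real $\lambda_i$ and distinct irreducible $P_i$. The formula
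$$
T=dd^c\max\Big(\sum_{\lambda_i>0}\lambda_i\log|P_i|,\ \sum_{\lambda_i<0}|\lambda_i|\log|P_i|\Big)
$$
defines a nonzero closed positive current on $\PP^2_\C$. Its potentials are locally bounded outside a finite set, so it has no mass on curves. Outside the polar curve it equals $dd^c\max(\sum\lambda_i\log|P_i|,0)$, hence it is invariant and diffuse.

Conversely, let $\F$ be non-dicritical and let $T$ be a nonzero diffuse invariant current. Take a reduction of singularities $\pi:X\to\PP^2_\C$ and write
\begin{equation}\label{eq:pullback}
\pi^*T=\widetilde T+\sum a_j[E_j];\qquad a_j\geq0,\qquad\widetilde T\cdot\pi^*T=T\cdot T>0,
\end{equation}
where $\widetilde T$ is diffuse and the $E_j$ are the exceptional curves. These curves are invariant, so $\pi^*T$ is an invariant current. By Proposition \ref{prop:index}, the support of $\widetilde T$ contains a nodal point. By Theorem \ref{teo:III} and Lemma \ref{lem:shimura}, we have (a) or (b). We proceed in two steps.

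\medskip
{\em First step: property {\rm(a)} holds.} Suppose that $\F=f^*{\mathcal R}$, where $f$ is dominant and $\mathcal R$ is a Riccati foliation over a curve $C$. There is no nonconstant morphism from $\PP^2_\C$ to a curve. So, when we resolve the indeterminacies of $f$, some exceptional curve $E$ dominates $C$, and $C$ is rational. Since $\F$ is non-dicritical, $E$ is invariant. Hence $f(E)$ is a curve invariant by $\mathcal R$ that dominates $C$.

If $f(E)$ has degree at least two over $C$, then $\mathcal R$ has two invariant sections after a finite base change. Placing them at $y=0$ and $y=\infty$, we see that $\mathcal R$ is defined by a closed form $dy/y-\beta$, where $\beta$ comes from the base. This gives (a).

If $f(E)$ is a section, we place it at $y=\infty$. Then $\mathcal R$ is the foliation of $\PP^1_\C\times\PP^1_\C$ given by
$$
dy=(a(x)y+b(x))\,dx,
$$
with $a,b$ rational. The image of $T$ is a nonzero diffuse invariant current, whose support meets every fiber transversal to $\mathcal R$.

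We claim that $a(x)dx$ has only simple poles. Suppose that it has a multiple pole, say at $x=0$. Finitely many substitutions $y\mapsto y+cx^j$ make $b$ holomorphic at $0$. Then the fiber $x=0$ consists of one leaf and two saddle-nodes. By Lemma \ref{lem:support}, the support misses this fiber. It then misses the nearby fibers as well, which is absurd.

The monodromy of $\mathcal R$ is a group of affine maps that preserves a nonzero finite measure on $\C$. It contains no nontrivial translation, so it is abelian and fixes a point of $\C$. This point gives a single valued solution of the equation. By the claim the solution has moderate growth, hence it is rational. We have two invariant sections, and (a) follows as before.

\medskip
{\em Second step: the closed form is defined on $\PP^2_\C$.} By Lemma \ref{lem:closed}, the foliation is defined on a cover by a closed logarithmic form $\eta$ with real residues, and $\eta^{\otimes2}$ descends to $\PP^2_\C$. If $d$ is the degree of $\F$, then $\eta^{\otimes2}$ is a rational section of $(N_\F^*)^{\otimes2}={\mathcal O}(-2d-4)$. Its poles have order at most two, since $\eta$ is logarithmic, and they lie on a reduced invariant curve $P=0$.

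Carnicer's theorem \cite{Car} states that a reduced invariant curve without dicritical points has degree at most $d+2$. Since the divisor of $\eta^{\otimes2}$ has degree $-2(d+2)$, it follows that $\deg P=d+2$, that all the poles are double and that there are no zeros. Hence $\eta$ is a constant multiple of $\omega/P$, where $\omega$ is a homogeneous form defining $\F$. Thus $\eta$ is a closed form on $\PP^2_\C$ with simple poles and real residues, that is, $\eta=\sum\lambda_i\,dP_i/P_i$ as in Theorem \ref{teo:I}.

The curves $P_i=0$ are invariant, and an atom of a transverse invariant measure also gives an invariant algebraic curve. This proves the last assertion of Theorem \ref{teo:I}.

\medskip
Finally, let $\F$ and $T$ be as in Corollary \ref{cor}. The current $T$ is diffuse, and we use the notation of (\ref{eq:pullback}). Suppose that $\supp\widetilde T$ contains a nodal point. The proof of Theorem \ref{teo:III} gives a rational flat section of $\mathcal P$, which we view on $\PP^2_\C$. Its poles are invariant curves, so it has none. We get a transverse projective structure on the simply connected set $\PP^2_\C\setminus\Sing\F$. Its developing map is a nonconstant rational first integral, contrary to the hypothesis.

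So $\supp\widetilde T$ contains no nodal point. By Proposition \ref{prop:index} and (\ref{eq:pullback}), the current $\pi^*T$ is not invariant. Therefore $a_j>0$ for some non-invariant curve $E_j$, and $T$ has positive Lelong number at the dicritical point $\pi(E_j)$. This proves Corollary \ref{cor}.

\begin{thebibliography}{99}

\bibitem{AR} M. Alkateeb, J. Rebelo, {\em Examples of harmonic foliated currents and singular Levi-flats on the projective plane}, arXiv:2304.03744.

\bibitem{BM} F. Bogomolov, M. McQuillan, {\em Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016.

\bibitem{Bos} J.-B. Bost, {\em Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem{Bru1} M. Brunella, {\em Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. 45 (1999).

\bibitem{Bru2} M. Brunella, {\em Inexistence of invariant measures for generic rational differential equations in the complex domain}, Bol. Soc. Mat. Mexicana 12 (2006).

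\bibitem{Bru3} M. Brunella, {\em Birational Geometry of Foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{CLS} C. Camacho, A. Lins Neto, P. Sad, {\em Minimal sets of foliations on complex projective spaces}, Publ. Math. IH\'ES 68 (1988).

\bibitem{CRS} F. Cano, M. Ravara-Vago, M. Soares, {\em Local Brunella's Alternative I. RICH Foliations}, arXiv:1309.6421.

\bibitem{Car} M. Carnicer, {\em The Poincar\'e problem in the nondicritical case}, Ann. of Math. 140 (1994).

\bibitem{Che} Z. Chen, {\em Directed harmonic currents near non-hyperbolic linearized singularities}, arXiv:2011.05909.

\bibitem{Dem} J.-P. Demailly, {\em Complex Analytic and Differential Geometry}, Chapter III.

\bibitem{DNS} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, {\em Unique ergodicity for foliations on compact K\"ahler surfaces}, arXiv:1811.07450.

\bibitem{LPT} F. Loray, J. V. Pereira, F. Touzet, {\em Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016).

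\bibitem{MM} D. Mar\'{\i}n, J.-F. Mattei, {\em Monodromy and topological classification of germs of holomorphic foliations}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{McQ} M. McQuillan, {\em Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem{Reb} J. Rebelo, {\em On closed currents invariant by holomorphic foliations, I}, Mosc. Math. J. 13 (2013).

\bibitem{Tou} F. Touzet, {\em Feuilletages holomorphes admettant une mesure transverse invariante}, arXiv:1409.3445.

\end{thebibliography}

\end{document}
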